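\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\Qb}{\breve{\Q}_p}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gota}{\mathfrak{a}}
\newcommand{\gotq}{\mathfrak{q}}
\newcommand{\gotB}{\mathfrak{B}}
\newcommand{\gotH}{\mathfrak{H}}
\newcommand{\gotX}{\mathfrak{X}}
\newcommand{\vep}{\varepsilon}
\newcommand{\Tb}{\overline{T}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
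\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\KS}{KS}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Power series expansions at supersingular points\\
and $p$-adic interpolation of Rankin--Selberg\\ special values at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a holomorphic cuspidal representation of weight $k\geq2$ for an indefinite quaternion algebra $D$ over $\Q$, let $K\subset D$ be an imaginary quadratic field, and let $p$ be a prime at which $D$ is split. When $p$ splits in $K$, a bounded measure is known to interpolate the toric periods that are the square roots of the central values $L(\pi_K\otimes\chi,\frac12)$. We remove the splitting hypothesis. For $p$ inert or ramified in $K$, including $p=2$, and for arbitrary $\pi_p$, we construct two bounded measures which interpolate these periods for all $\chi$ of large infinity type and all conductors at $p$ at once, with interpolation factors that are local at $p$. We also prove that one measure cannot do so. The main step is to show that the bounded sections of type $\pi_p$ on the Lubin--Tate tower form a free module of rank two over the anticyclotomic Iwasawa algebra. Non-vanishing results follow that are uniform in the infinity type and in the conductor.
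\end{abstract}

\section*{Introduction}

Fix an indefinite quaternion algebra $D$ over $\Q$ of discriminant $\Delta\geq1$ and a cuspidal representation $\pi$ of $D^\times$ generated by a holomorphic form of weight $k\geq2$. The level and the central character $\vep$ are arbitrary. Let $\rho\colon K\hookrightarrow D$ be an embedding of an imaginary quadratic field, with fixed point $\tau$ in the upper half-plane $\gotH$, and let $p\nmid\Delta$ be a prime.

In \cite{Mori}, Mori expands a newform of $\pi$ in the Serre--Tate parameter at the conjugates of $\tau$ and reads the expansions as a bounded measure. Up to periods and local factors, the squares of its moments are central values $L(\pi_K\otimes\chi,\frac12)$, for Hecke characters $\chi$ of growing infinity type. The main theorem of \cite{Mori} requires $k$ to be even, $p$ to be odd and split in $K$, and the conductor $c$ of $\rho$ to be prime to $p$ with $\calO_{K,c}^\times=\{\pm1\}$. The essential hypothesis is that $p$ splits. Otherwise the CM points are supersingular, their deformation space is not a formal torus, and Mahler's theorem no longer turns expansions into measures.

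The goal of this paper is to remove that hypothesis, and the others with it. \emph{From now on $p$ is inert or ramified in $K$.} We replace the group law on the deformation space by the action of $K_p^\times$ on it. The space of all bounded expansions is too large to be described by finitely many measures. The part of it that transforms under $\GL_2(\Q_p)$ like $\pi_p$, however, is free of rank two over the Iwasawa algebra of $K_p^\times/\Q_p^\times$ (theorem \ref{th:rank}). We bound the rank from above by reducing modulo $p$ at the boundary of the Lubin--Tate tower. We bound it from below by evaluating primitives at CM points of the two opposite CM types.

To state the result, twist $\pi$ by a power of the norm so that $\vep_\infty(z)=z^k$. Let $\gotX$ be the set of Hecke characters $\chi$ of $K$ such that
\begin{equation}\label{eq:chars}
\chi|_{\A^\times}=\vep^{-1},\qquad \chi_\infty(z)=z^{-k-r}\bar z^{\,r}\quad\text{for some } r\geq0,
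\end{equation}
and such that $\chi_p^{-1}$ occurs in the restriction of $\pi_p$ to $\rho(K_p^\times)$. The last requirement is the usual condition on the root number at $p$, without which all toric periods vanish. It excludes finitely many $\chi_p$, and none if $\pi_p$ is a principal series. The $p$-adic avatar of $\chi$ is the character $\hat\chi(t)=\chi(t)t_p^{-k-r}\bar t_p^{\,r}$ of $K^\times\backslash\A_{K,f}^\times$. Its component $\hat\chi_p$ belongs to the set
$$
\Theta=\{\theta(a)=\chi_p(a)a^{-k-r}\bar a^{\,r}\ :\ r\geq0,\ \chi_p^{-1}\text{ occurs in }\pi_p\}
$$
of characters of $K_p^\times$. For each such $\chi_p$ fix a non-zero $\chi_p^{-1}$-eigenvector $v_{\chi_p}$ of $\pi_p$. Write $\pi_f=\pi^p\otimes\pi_p$. For $\phi\in\pi^p$ consider the toric period
$$
J(\phi,\chi)=\int_{K^\times\A_f^\times\backslash\A_{K,f}^\times}
\delta_k^{(r)}\bigl(\rho(t)(\phi\otimes v_{\chi_p})\bigr)(\tau)\,\chi(t)\,dt,
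$$
where $\delta_k^{(r)}$ is the iterated Maass operator and $dt$ has mass $1$. For a pure tensor $\phi$, Waldspurger's formula reads
\begin{equation}\label{eq:wald}
J(\phi,\chi)^2=A(\phi,\chi)\,L(\pi_K\otimes\chi,\tfrac12),
\end{equation}
where $A(\phi,\chi)$ is a product of local terms, non-zero when $\phi$ is a test vector for $\chi$ (see \S\ref{se:toric}).

Fix a character $\chi_0$ satisfying \eqref{eq:chars} with $r=0$. Given $\phi$, let $U$ be any compact open subgroup of the prime-to-$p$ finite ideles of $K$ so small that it fixes $\phi$, that $\chi_0(U)=1$, and that $K_p^\times/\Q_p^\times$ injects into the anticyclotomic class group
$$
\calG_U=K^\times\A_f^\times U\backslash\A_{K,f}^\times .
$$
Let $\gotX_U$ be the set of $\chi\in\gotX$ trivial on $U$. For these, $\hat\chi/\hat\chi_0$ is a character of $\calG_U$. Finally, let $\Omega$ be the quotient of an archimedean and a $p$-adic CM period defined in \S\ref{se:shimura}.

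\begin{thm}\label{th:main}
Let $p\nmid\Delta$ be any prime that does not split in $K$. There is a function
$(E_1,E_2)\colon\Theta\to\C_p^2\setminus\{(0,0)\}$, constructed from the local data $(K_p,\pi_p,k)$ alone, with the following properties.
\begin{enumerate}
\item For every $\phi$ and $U$ as above there is a unique pair of bounded measures $\mu_1,\mu_2$ on $\calG_U$ such that, for all $\chi\in\gotX_U$,
\begin{equation}\label{eq:main}
\frac{J(\phi,\chi)}{r!\,\Omega^{k+2r}}=
E_1(\hat\chi_p)\int_{\calG_U}\frac{\hat\chi}{\hat\chi_0}\,d\mu_1+
E_2(\hat\chi_p)\int_{\calG_U}\frac{\hat\chi}{\hat\chi_0}\,d\mu_2 .
\end{equation}
If $\phi$ is a pure tensor, the square of the right hand side is therefore
$A(\phi,\chi)L(\pi_K\otimes\chi,\frac12)/(r!\,\Omega^{k+2r})^2$.
\item Two measures are necessary. There is no function $E\colon\Theta\to\C_p$ such that, for every $\phi$, the left hand side of \eqref{eq:main} has the form $E(\hat\chi_p)\int\hat\chi/\hat\chi_0\,d\mu$ on $\gotX_U$ for a measure $\mu$ depending on $\phi$.
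\item Suppose that $\pi_p\simeq\pi_p\otimes\eta$, where $\eta$ is the quadratic character of $K_p/\Q_p$. Then there is a local sign $\sg(\chi_p)=\pm1$, and $(E_1,E_2)$ can be chosen so that $E_2(\hat\chi_p)=0$ when the sign is $+1$ and $E_1(\hat\chi_p)=0$ when it is $-1$. Each measure then interpolates by itself the periods of one sign, with a factor that never vanishes.
\end{enumerate}
\end{thm}

In part 2 the factor $E$ is an arbitrary function of $r$ and $\chi_p$. So no choice of Euler factors, Gamma factors and periods extends the one-measure interpolation of the toric periods to a non-split prime. Part 3 applies, for example, to a newform of level prime to an inert prime $p$ with $a_p=0$. The sign is then the parity of the exponent of the conductor of $\chi_p$.

The expectation that such measures should lead to non-vanishing results is expressed in \cite{Mori}. We obtain the following, in which the infinity type and the conductor vary at the same time.

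\begin{cor}\label{co:main}
\begin{enumerate}
\item There is one subgroup $U$ such that, for every $\theta\in\Theta$, at least one of the boundedly many $\chi\in\gotX_U$ with $\hat\chi_p=\theta$ satisfies $L(\pi_K\otimes\chi,\frac12)\neq0$.
\item Suppose that $\pi_p\simeq\pi_p\otimes\eta$ and that $L(\pi_K\otimes\chi_1,\frac12)\neq0$ for one $\chi_1\in\gotX$. Consider the $\chi\in\gotX$ of the same sign as $\chi_1$ such that $\hat\chi/\hat\chi_1$ factors through the anticyclotomic $\Z_p$-extension of $K$. Then $L(\pi_K\otimes\chi,\frac12)\neq0$ for all but finitely many of them.
\end{enumerate}
\end{cor}

We now compare the theorem with earlier work. For split $p$, besides \cite{Mori}, see Bertolini, Darmon and Prasanna \cite{BDP}, Brako\v{c}evi\'c \cite{Bra}, Hsieh \cite{Hsi}, Brooks \cite{Bro}, and Liu, Zhang and Zhang \cite{LZZ}. For non-split $p$, Kriz \cite{Kri} defined a continuous function with an approximate interpolation property. Andreatta and Iovita \cite{AI} obtained an exact interpolation for $p$ odd, $\pi_p$ unramified and $\chi_p$ sufficiently ramified. Fan and Wan \cite{FW} extended it to Shimura curves, to all $p$ and to general ramification, provided that $\pi_p$ is a principal series. The functions of \cite{AI,FW} are locally analytic and are defined on small discs of characters, one conductor at a time. Theorem \ref{th:main} gives bounded functions on the whole character space, ties all conductors together, and allows special and supercuspidal $\pi_p$.

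Bounded measures at non-split primes are known for the Hecke $L$-values of CM elliptic curves, by work of Rubin \cite{Rub}, of Burungale, Kobayashi and Ota \cite{BKO}, and of the same authors with Nakamura \cite{BKNO}. There one writes an elliptic unit in a basis of a local Galois cohomology module of rank two, and the basis contributes a local period to the interpolation formula. We have borrowed this pattern, and part 3 of the theorem is an automorphic counterpart of their sign decomposition. No Galois cohomology is used here.

Some other ideas come from elsewhere. The operator $\psi$ and the finiteness of its kernel over an Iwasawa algebra are modelled on the cyclotomic theory \cite{CC}. Depletion is phrased in the Kirillov model as in \cite{LZZ}. The relation between the Lubin--Tate disc and the anticyclotomic tower goes back to Gross \cite{Gro}, and Wei \cite{Wei} uses it to lift the field of norms. Isotypic spaces of functions on the Drinfeld tower are studied by Dospinescu and Le Bras \cite{DLB}. Zhao \cite{Zha} proves, by different methods, finiteness over a ramified torus for a class of admissible representations.

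Two things are not done here. The factors $E_1,E_2$ are Taylor coefficients of two fixed local sections, and we have no closed formula for them. Also, as in \cite{Mori,AI,FW}, the primes dividing $\Delta$ are excluded. At those primes only finitely many $\chi_p$ occur and the geometry is that of Drinfeld's half-plane, see \cite{Fra}.

\subsection*{Notations and conventions.}

We fix an isomorphism $\C\simeq\C_p$. Let $\kk$ be the residue field of $\C_p$, $W=W(\kk)$ and $\Qb=W[1/p]$. The coefficient field $L\subset\C_p$ is a finite extension of $\Qb$ containing $K_p$, with integers $\calO$ and uniformizer $\varpi$. We enlarge it finitely many times without comment. The representations $\pi^p$ and $\pi_p$ stand for their models over $L$, and eigenvectors are taken in $\pi_p\otimes\C_p$. A (bounded) measure on a profinite abelian group $H$ is an element of $\calO[[H]][1/p]$ for some such $L$.

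Put $T=K_p^\times$, $\Tb=T/\Q_p^\times$ and $\Lambda=\calO[[\Tb]][1/p]$. The group $\Tb$ is the product of $\Z_p$ and a finite group. Hence $\Lambda$ is a finite product of principal ideal domains isomorphic to $\calO[[X]][1/p]$, which we call its components.

Let $G=\GL_2(\Q_p)$, let $Q$ be its upper triangular subgroup and $N=\{n(b)\}$ the unipotent radical of $Q$. Put
$$
P=\begin{pmatrix}\Z_p^\times&\Z_p\\0&1\end{pmatrix},\qquad
d_1=\diag(p^{-1},1),\qquad d_2=\diag(p^{-1},p).
$$
The representation $\pi_p$ is absolutely irreducible and infinite dimensional. We use two facts about it.
\begin{itemize}
\item The span $\pi_p(N)$ of the vectors $n(b)v-v$ has finite codimension and is irreducible under $Q$. It contains a vector $v_0\neq0$ fixed by $P$ such that
\begin{equation}\label{eq:depl}
\textstyle\sum_{b\in p^{-1}\Z_p/\Z_p}n(b)v_0=0,
\end{equation}
namely the characteristic function of $\Z_p^\times$ in the Kirillov model \cite[\S2]{JL}.
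\item Under $\rho(T)$ the space $\pi_p\otimes\C_p$ is a direct sum of distinct characters, and all but finitely many smooth characters extending $\vep_p$ occur \cite{Tun,Sai}.
\end{itemize}

\section{Background}

\subsection{The Lubin--Tate tower.}\label{se:LT}

Let $\XX$ be a connected $p$-divisible group of dimension $1$ and height $2$ over $\kk$. Let $B=\End(\XX)\otimes\Q$ be the quaternion division algebra over $\Q_p$, with maximal order $\calO_B$ and uniformizer $\Pi$. For $i\in\Z$ and $n\geq0$ let $R_n^i$ be the complete local $W$-algebra classifying $p$-divisible groups $X$ with a quasi-isogeny $\beta\colon\XX\to X\otimes\kk$ of height $i$ and a Drinfeld structure of level $p^n$. Let $M_n^i$ be its rigid generic fibre over $L$, so that $R_n^i\otimes_WL$ is the ring of bounded functions on $M_n^i$. Put $M_n=\coprod_iM_n^i$ and $R_\infty^i=\bigcup_nR_n^i$.

A point of the tower $(M_n)_n$ is a triple $(X,\beta,\alpha)$ up to quasi-isogeny, where $\alpha\colon\Q_pe_1\oplus\Q_pe_2\simeq V_pX$. The group $B^\times\times G$ acts by $(X,\beta,\alpha)(b,g)=(X,\beta b,\alpha g)$. It acts on the left, by pull-back, on functions and on sections of the line bundle $\calL$ of invariant differentials of $X$. We recall the facts that we need.

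\begin{itemize}
\item[(a)] $R_0^i=W[[u]]$. We fix a generator $\sigma$ of $\calL$ over $R_0^i$ and choose $u$ so that the Hasse invariant is $u\sigma^{p-1}$. For $n\geq1$ the ring $R_n^i$ is regular, and finite flat over $R_0^i$. The coordinates $z_{n,1},z_{n,2}$ of the points $\alpha(e_1/p^n),\alpha(e_2/p^n)$ are a regular system of parameters. The extension $R_n^i[1/p]$ of $R_0^i[1/p]$ is \'etale and Galois with group $\GL_2(\Z/p^n)$. See \cite[\S4]{Dri} and \cite[Ch.~5, \S12.4]{KM}.
\item[(b)] The action of $B^\times\times G$ comes from isomorphisms between the rings $R_\infty^i$. If $g\Z_p^2\supset\Z_p^2$, then $g$ divides $X$ by the subgroup that the Drinfeld structure attaches to $g\Z_p^2/\Z_p^2$. The group $\calO_B^\times$ acts on $R_n^i$ and on $\calL$ continuously for the topology of the maximal ideal. See \cite[\S2]{Str1}.
\item[(c)] For $n\geq1$ the geometric connected components of $M_n$ are defined over $L(\mu_{p^n})$. They form a torsor under $\Q_p^\times/(1+p^n\Z_p)$, on which $(b,g)$ acts by $\det(g)\Nrd(b)^{-1}$ \cite{Str2}.
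\item[(d)] Let $\DD$ be the contravariant Dieudonn\'e module of $\XX$ tensored with $L$. Then $\beta^*$ identifies the de Rham bundle $\calH\supset\calL$, with its Gauss--Manin connection, with the constant bundle of fibre $\DD$. The period map $M_n\to\PP(\DD)$, which sends a point to the line $\beta^*\calL$, is \'etale and $G$-invariant, and it intertwines $b\in B^\times$ with $b^*$. See \cite{HG} and \cite[Ch.~5]{RZ}.
\item[(e)] Let $\gamma\in\calO_B^\times$ lie in $\Z_p+\Pi^l\calO_B$ but not in $\Z_p+\Pi^{l+1}\calO_B$, where $l=2m+j\geq1$ and $j\in\{0,1\}$. Then, in $\kk[[u]]$,
$$
\ord_u\Bigl(\frac{\gamma u}{u}-1\Bigr)=(p+1)\frac{p^m-1}{p-1}+jp^m .
$$
This is Keating's theorem \cite[Theorem 1.1]{Kea}, since $\gamma$ lifts to an automorphism of $X$ over $\kk[u]/(u^s)$ exactly when $\gamma u\equiv u\bmod u^s$.
\item[(f)] The space of analytic $1$-forms on $M_n^i\otimes\C_p$ modulo exact forms is finite dimensional. Indeed $M_n^i$ is the residue class of a supersingular point in a complete modular curve, so \cite[\S4]{Col} or \cite{GK} applies.
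\end{itemize}

\subsection{CM points and expansions.}\label{se:cm}

Let $x=(X,\beta,\alpha)$ be a $\C_p$-point of the tower such that $K_p$ acts on $X$ up to isogeny, and acts on its Lie algebra through the inclusion $K_p\subset\C_p$. Such a point is unique up to the action of $B^\times\times G$. It defines embeddings $K_p\subset B$ and $\rho\colon K_p\to{\rm M}_2(\Q_p)$ such that $x\,(a,\rho(a))=x$ for all $a\in T$.

Fix a basis $\omega,\bar\omega$ of $\DD$ with $a^*\omega=a\omega$ and $a^*\bar\omega=\bar a\bar\omega$. The period of $x$ is the line of $\omega$. Near $x$ the bundle $\calL$ has a unique generator of the form $s=\omega+w\bar\omega$, and $w$ is a local parameter by (d). So an analytic section $h$ of $\calL^k$ on some $M_n$ has an expansion
$$
h=f(w)\,s^k,\qquad f(w)=\sum_{r\geq0}c_r(h)\,w^r .
$$
Since $a^*s=a\bigl(\omega+(\bar a/a)w\bar\omega\bigr)$, we have
\begin{equation}\label{eq:weight}
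c_r\bigl((a,\rho(a))h\bigr)=a^{-k-r}\bar a^{\,r}c_r(h)\qquad(a\in T).
\end{equation}

\begin{dfn}
Let $\calA_n^i=(R_n^i\otimes_WL)\sigma^k$ be the space of bounded sections of $\calL^k$ on $M_n^i$, and let $\calA=\bigcup_n\prod_i\calA_n^i$. Put
$$
\MM=\Hom_G(\pi_p,\calA).
$$
For $\theta\in\Theta$, given by $\chi_p$ and $r$, define $\ell_\theta\colon\MM\to\C_p$ by $\ell_\theta(F)=c_r(F(v_{\chi_p}))$.
\end{dfn}

The group $B^\times$ acts on $\MM$, and its centre acts by $z^{-k}\vep_p(z)^{-1}$. Let $\theta_0$ be an extension of this character to $T$ such that $a^k\theta_0(a)$ is smooth; later it will be $\hat\chi_{0,p}$. Twisting the action of $T$ by $\theta_0^{-1}$ gives an action of $\Tb$. By the continuity in (b), this makes $\MM$ a $\Lambda$-module. Another choice of $\theta_0$ changes the module structure by an automorphism of $\Lambda$.

\begin{lem}\label{le:sep}
We have $\ell_\theta(aF)=\theta(a)\ell_\theta(F)$ for $a\in T\subset B^\times$. If $\ell_\theta(F)=0$ for all $\theta\in\Theta$, then $F=0$.
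\end{lem}

\begin{proof}
We have $aF(v_{\chi_p})=\chi_p(a)\,(a,\rho(a))F(v_{\chi_p})$, so the first assertion follows from \eqref{eq:weight}. If all $\ell_\theta(F)$ vanish, then $F(v)$ vanishes near $x$ for every eigenvector $v$, hence for every $v$. Therefore every $F(v)$ vanishes near every point of $xG$. This orbit meets every disc $M_0^i$ and is stable under $\GL_2(\Z_p)$. So it meets every geometric component of every $M_n$.
\end{proof}

\begin{rem}\label{re:cont}
The following principle will be used twice. Let $h$ be an analytic section of $\calL^k$, or of a tensor construction on $\calH$, and let $y$ be a point. The period map identifies a neighbourhood of $y$ in $M_n$ with a disc in $\PP(\DD)$, where the bundle is the restriction of a homogeneous one. Thus the germ of $bh$ at $y$ makes sense for all $b$ near $1$ in $(B\otimes\C_p)^\times\simeq\GL_2(\C_p)$, and its Taylor coefficients are convergent power series in $b$. For $b\in B^\times$ near $1$ it is the true germ, because $yb\to y$ as $b\to1$ by (b). A convergent power series that vanishes near $1$ on a dense subgroup of $B^\times$ is zero. So a linear relation between finitely many such coefficients that holds on a dense subgroup of $B^\times$ holds near $1$ in $\GL_2(\C_p)$.

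We shall apply this to the unipotent elements $n_t$ and $\bar n_t$ given by
$$
n_t^*(\omega,\bar\omega)=(\omega+t\bar\omega,\ \bar\omega),\qquad
\bar n_t^*(\omega,\bar\omega)=(\omega,\ \bar\omega+t\omega).
$$
\end{rem}

\begin{lem}\label{le:jets}
Let $S\neq0$ be a subspace of $\MM\otimes_L\C_p$ stable under a dense subgroup of $B^\times$, and let $v\neq0$ be a vector of $\pi_p\otimes\C_p$. Then the linear forms $F\mapsto c_r(F(v))$, $r\geq0$, are linearly independent on $S$. In particular $S$ is infinite dimensional and no $\ell_\theta$ vanishes on it.
\end{lem}

\begin{proof}
If $F\neq0$ then $F(v)\neq0$, by irreducibility. By (c) the dense subgroup permutes the geometric components of $M_n$ transitively. So we can choose $F\in S$ such that $h=F(v)$ has a non-zero germ $f(w)s^k$ at $x$.

Suppose that a finite sum $\sum A_rc_r$ with $A_m\neq0$ gives the zero form on $S$. By remark \ref{re:cont}, $\sum A_rc_r(bh)=0$ for all $b$ near $1$ in $\GL_2(\C_p)$. The diagonal torus acts on the $c_r$ through distinct characters, so $c_m(bh)=0$ for all $b$ near $1$. As $n_t$ changes $f(w)$ into $f(w+t)$, the $m$-th derivative of $f$ vanishes and $f$ is a polynomial. The same argument applies to $\bar n_th$ for small $t$. But the expansion of $\bar n_th$ is
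$$
(1+tw)^{-k}f\Bigl(\frac{w}{1+tw}\Bigr),
$$
which for $t\neq0$ has a pole of order $k+\deg f$. This is a contradiction.
\end{proof}

\subsection{Shimura curves.}\label{se:shimura}

Let ${\rm Sh}$ be the tower of Shimura curves of $D^\times$, without cusps if $\Delta=1$. It classifies abelian surfaces up to isogeny with an action of $D$ and a level structure. A rank one idempotent of $D\otimes\Q_p\simeq{\rm M}_2(\Q_p)$ cuts out bundles $\calL\subset\calH$ of ranks $1$ and $2$ from the de Rham cohomology of the universal surface. With our normalization of $\pi$, the space $\pi^p\otimes\pi_p$ is realized in the sections of $\calL^k$ over ${\rm Sh}\otimes L$.

The point $[\tau,1]$ of ${\rm Sh}(\C)$ is a surface $A_\tau$ with an action of $K$ commuting with $D$. We embed $K$ in $\C$ by its action on the Lie algebra. Since $p$ does not split, $A_\tau$ has a supersingular reduction $\bar A$, and the idempotent cuts out of its $p$-divisible group a point $x$ as in \S\ref{se:cm}. The algebra $\gotB=\End_D(\bar A)\otimes\Q$ has completion $B$ at $p$, and the level structure identifies it with $D$ at the other finite places.

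By the theorem of Serre and Tate, the universal group over $R_0^i$ comes from an abelian surface over $R_0^i$ whose special fibre is $p$-isogenous to $\bar A$. Transporting the prime-to-$p$ level structure gives morphisms from the schemes $\Spec R_n^i[1/p]$ to the curves of the tower. They are $G$-equivariant and compatible with $\calL$, $\calH$ and the connection; this is the uniformization of \cite[Ch.~6]{RZ}. Pull-back therefore attaches to every $\phi\in\pi^p$ an element
$$
F_\phi\in\MM,\qquad F_\phi(v)=\text{the pull-back of }\phi\otimes v .
$$

\begin{lem}\label{le:global}
The $F_\phi$ form a non-zero subspace of $\MM$, stable under the dense subgroup $\gotB^\times$ of $B^\times$.
\end{lem}

\begin{proof}
For $b\in\gotB^\times$, replacing $\beta$ by $\beta b$ has the same effect on the point of ${\rm Sh}$ as translating the prime-to-$p$ level structure by the prime-to-$p$ part $b^p$ of $b$. Hence $bF_\phi=F_{b^p\phi}$. If all $F_\phi$ were zero, every form in $\pi_f$ would vanish on the connected component of $[\tau,1]$. This is impossible, since $D^\times(\A_f)$ permutes the components transitively.
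\end{proof}

It remains to compute $c_r$ over $\C$. On $\gotH$ the bundle $\calH$ has a horizontal basis $\varsigma_1,\varsigma_2$ such that $\varsigma(z)=z\varsigma_1+\varsigma_2$ generates $\calL$, and a modular form $f$ corresponds to the section $f(z)\varsigma(z)^k$. The eigenlines of $K$ in the fibre at $\tau$ are spanned by $\varsigma(\tau)$ and $\varsigma(\bar\tau)$. Let $y={\rm Im}\,\tau$. After rescaling $\varsigma$ by a constant, there is $\Omega\in\C^\times\simeq\C_p^\times$ with
$$
\omega=\Omega\,\varsigma(\tau),\qquad\bar\omega=(4\pi y\Omega)^{-1}\varsigma(\bar\tau).
$$
For an algebraic basis $\omega,\bar\omega$ this would be the archimedean period of $A_\tau$. Ours comes from the Dieudonn\'e module, so $\Omega$ is that period divided by a $p$-adic one.

Put $\zeta=(z-\tau)/(z-\bar\tau)$. Then $(1-\zeta)\varsigma(z)=\varsigma(\tau)-\zeta\varsigma(\bar\tau)$. The section $s$ and the parameter $w$ are determined by the algebraic connection on the formal neighbourhood of the point, so they can be computed over $\C$. We find $s=\Omega(1-\zeta)\varsigma(z)$ and $w=-4\pi y\Omega^2\zeta$. Let $\delta_k=\frac1{2\pi i}\bigl(\frac{d}{dz}+\frac{k}{z-\bar z}\bigr)$ and $\delta_k^{(r)}=\delta_{k+2r-2}\circ\dots\circ\delta_k$. The classical identity
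$$
(1-\zeta)^{-k}f(z)=\sum_{r\geq0}\delta_k^{(r)}f(\tau)\frac{(-4\pi y\zeta)^r}{r!}
$$
(compare \cite[Proposition 17]{Zag}) now gives
\begin{equation}\label{eq:maass}
c_r(f\varsigma^k)=\frac{\delta_k^{(r)}f(\tau)}{r!\,\Omega^{k+2r}} .
\end{equation}

\section{Expansions and measures}

This section is local. Of \S\ref{se:shimura} we retain only that $\MM\neq0$.

\subsection{A valuation at the boundary.}

The group $X$ is ordinary over $\kk((u))$. So at each prime of $R_n^i$ minimal over $p$, the points of $X[p^n]$ that reduce to zero form a cyclic group of order $p^n$.

\begin{lem}\label{le:prime}
For $n\geq1$ there is exactly one prime $\gotq_n$ of $R_n^i$, minimal over $p$, at which $\alpha(e_1/p^n)$ reduces to zero. It is generated by $z_{n,1}$, and $R_n^i/\gotq_n=\kk[[z_{n,2}]]$. The primes $\gotq=\bigcup\gotq_n$ of the rings $R_\infty^i$ are permuted by $B^\times\times Q$.
\end{lem}

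\begin{proof}
Such a prime exists because $\GL_2(\Z/p^n)$ is transitive on cyclic subgroups of order $p^n$. It has height one and contains the regular parameter $z_{n,1}$, which therefore generates it. Among the primes of $R_\infty^i$ minimal over $p$, the prime $\gotq$ is the one for which $\alpha(e_1)$ spans the rational Tate module of the connected part of $X$. Quasi-isogenies preserve that line, $Q$ preserves $\Q_pe_1$, and $B^\times$ does not change $(X,\alpha)$.
\end{proof}

Let $\calF=\calF^i$ be the fraction field of $R_\infty^i$ and $|\cdot|$ its absolute value at $\gotq$, with $|p|=p^{-1}$. The residue field is $\bigcup\kk((z_{n,2}))$. It carries the valuation $\ord$ with $\ord(u)=1$. We norm sections by
$$
\Bigl\|\sum_{0\leq j<[L:\Qb]}(a_j\otimes\varpi^j)\sigma^k\Bigr\|_i=\max_j|a_j|\,|\varpi|^j\qquad(a_j\in\calF^i).
$$
By lemma \ref{le:prime}, an element of $Q$ multiplies the norm on each component by a constant, and $\calO_B^\times$ acts by isometries.

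The central element $p\in G$ shifts the index $i$ by two. So an element $h\in\calA$ on which the centre of $G$ acts by $\vep_p$ is determined by its components $0$ and $1$. For such $h$ put $\|h\|=\max(\|h\|_0,\|h\|_1)$. Every element of $Q$ is bounded for this norm.

Modulo $\gotq$, the subgroup generated by the Drinfeld point $\alpha(e_1/p^m)$ is the kernel of the $m$-th power of Frobenius. Thus, by (b), $d_1$ replaces $X$ by $X^{(p)}$ modulo $\gotq$, and $d_2$ replaces it by $X^{(p^2)}$. In particular $d_2$, which preserves each $R_\infty^i$ and the valuation ring $R_\infty^i/\gotq$, multiplies $\ord$ by $p^2$.

\begin{lem}\label{le:frob}
Let $\Xi\neq0$ be a polynomial with coefficients in $\Qb$. For all $n\geq1$ and $i$ there are a constant $C>0$ and a subspace of finite codimension in $\calA_n^i$, closed for $\|\cdot\|_i$, on which $\|\Xi(d_2)h\|_i=C\|h\|_i$.
\end{lem}

\begin{proof}
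It suffices to treat $L=\Qb$. Extend $\ord$ to $\calF^\times$ as follows: if $|a^m|=|p^l|$, let $\ord(a)$ be $1/m$ times the order of the residue of $a^mp^{-l}$. Then $a\mapsto(-\log|a|,\ord a)$ is a valuation of rank two. Hence a sum of elements with pairwise distinct orders has the absolute value of its largest term.

Put $\ord(a\sigma^k)=\ord(a)$. There are constants $c_1,c_2$ with
$$
\|d_2h\|_i=c_1\|h\|_i,\qquad\ord(d_2h)=p^2\ord(h)+c_2 .
$$
Let $o$ be the fixed point of this affine map. If $\ord(h)\neq o$, then the sections $d_2^jh$ have distinct orders. Writing $\Xi=\sum\xi_jZ^j$, we get $\|\Xi(d_2)h\|_i=C\|h\|_i$ with $C=\max|\xi_j|c_1^j$.

It remains to avoid the order $o$. Let $\hat\calF_n$ be the completion of $\Frac R_n^i$. Its ring of integers modulo $p$ has finitely many graded pieces $z_{n,1}^j\kk((z_{n,2}))$. In each piece, the series whose coefficient of order $o$ is zero form a $\kk$-subspace of codimension at most one. Choose bases of these subspaces and complete them to bases of the pieces. Lifts of these elements form an orthogonal basis of $\hat\calF_n$ over $\Qb$. The closed span of the lifts of the bases of the subspaces has finite codimension and contains no element of order $o$. Intersect it with $R_n^i[1/p]$.
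\end{proof}

From now on fix $n\geq1$ such that $v_0$ is fixed by the principal congruence subgroup of level $p^n$. Put
$$
\|F\|=\|F(v_0)\|,\qquad\MM^\circ=\{F\in\MM:\|F\|\leq1\}.
$$
This is a norm on $\MM$, because $v_0$ generates $\pi_p$. It sees only one prime of $R_n^i$ over $p$, but it controls the others.

\begin{pro}\label{pr:norms}
There is an integer $c$ such that, for every $F\in\MM^\circ$ and $i=0,1$, the $i$-th component of $F(v_0)$ lies in $p^{-c}(R_n^i\otimes_W\calO)\sigma^k$.
\end{pro}

\begin{proof}
Put $\|F\|_{\sup}=\max\|F(gv_0)\|$, where $g$ runs over $\GL_2(\Z/p^n)$. The ring $R_n^i$ is normal, and its primes minimal over $p$ are the conjugates of $\gotq_n$. So $\|F\|_{\sup}$ is equivalent to the norm of $F(v_0)$ with respect to the lattices in the statement. We must show that $\|\cdot\|$ and $\|\cdot\|_{\sup}$ are equivalent.

The map $F\mapsto F(v_0)$ identifies $\MM$ with the space of sections of level $p^n$ killed by the annihilator of $v_0$ in $L[G]$. This is a closed subspace of $\calA_n^0\oplus\calA_n^1$ for the lattice norm. Hence $\MM$ is complete for $\|\cdot\|_{\sup}$.

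As $\pi_p/\pi_p(N)$ is finite dimensional, there is a polynomial $\Xi\neq0$ over $\Qb$ with $\Xi(d_2)\pi_p\subset\pi_p(N)=L[Q]v_0$. Elements of $Q$ are bounded, so there is $C'$ with
$$
\|\Xi(d_2)F(gv_0)\|\leq C'\|F\|\qquad\text{for all }F\in\MM,\ g\in\GL_2(\Z/p^n).
$$
Let $\MM_1$ be the space of $F$ such that the components $0$ and $1$ of every $F(gv_0)$ lie in the subspaces of lemma \ref{le:frob}. It has finite codimension, it is closed for $\|\cdot\|_{\sup}$, and the two norms are equivalent on it. So it is complete, hence closed, for both norms. Each norm therefore induces the product topology on the sum of $\MM_1$ and a finite dimensional complement.
\end{proof}

\subsection{Depleted sections modulo $p$.}

Fix $i\in\{0,1\}$. For $m\geq1$ the decomposition group of $\gotq_m$ in $\GL_2(\Z/p^m)$ is the upper triangular group. The inertia group fixes the reduction of $\alpha(e_2/p^m)$, a point of order $p^m$, so it lies in the image of $P$. Hence $p$ is a uniformizer of the fixed field $\calF^P$, and the residue field $\II$ of $\calF^P$ is Galois over $\kk((u))$. Its Galois group is the centre $\Z_p^\times$ of $\GL_2(\Z_p)$. (This is the Igusa tower.) The subextension of degree $p-1$ is $\kk((u^{1/(p-1)}))$.

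Put $\gota=u^{1/(p-1)}\sigma$. Its $(p-1)$-th power is the Hasse invariant, so every pro-$p$ subgroup of $\calO_B^\times$ fixes $\gota$. For $F\in\MM^\circ$, the $i$-th component of $F(v_0)$ lies in the unit ball of $(\calF^P\otimes L)\sigma^k$. We write its reduction modulo $\varpi$ as $f_F^i\,\gota^k$, with $f_F^i\in\II$. Note that $f_F^0=f_F^1=0$ if and only if $F\in\varpi\MM^\circ$.

\begin{lem}\label{le:psi}
There are $a\in\frac1{p-1}\Z$ and a $\kk((u^p))$-subspace $V^i\subset u^a\kk((u))$, stable under $\calO_B^\times$, such that $f_F^i\in V^i$ for all $F\in\MM^\circ$ and $d/du$ is injective on $V^i$.
\end{lem}

\begin{proof}
The central subgroup $\Z_p^\times$ acts on $F(v_0)$ by $\vep_p$, whose reduction modulo $\varpi$ has order dividing $p-1$. So all $f_F^i$ lie in one eigenspace $u^a\kk((u))$ of $\kk((u^{1/(p-1)}))$.

Let $P'=d_1Pd_1^{-1}$. It contains $P$ with index $p$, and the $n(b)$ in \eqref{eq:depl} represent the cosets. We have $(\calF^i)^{P'}=d_1\bigl((\calF^{i+1})^P\bigr)$. Modulo $\gotq$ the map $d_1$ classifies $X^{(p)}$, so it carries $R_0^{i+1}$ onto $\kk[[u^p]]$. Hence the residue field of $\calF^{P'}$ is separable over $\kk((u^p))$. It contains $u^p$ but not $u$. As $[\calF^P:\calF^{P'}]\leq p$, this degree is $p$, and the residue extension is purely inseparable of degree $p$. Since $[\II:\II^p]=p$, the residue field of $\calF^{P'}$ is $\II^p$.

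The trace of $\II/\II^p$ is zero. So the operator
$$
\psi=\frac1p\sum_{b\in p^{-1}\Z_p/\Z_p}n(b)\colon\ \calF^P\to\calF^{P'}
$$
preserves integers. It reduces to an $\II^p$-linear map $\bar\psi\colon\II\to\II^p$ which is the identity on $\II^p$ and commutes with $\calO_B^\times$. Let $V^i$ be the kernel of $\bar\psi$ on $u^a\kk((u))$. It contains no non-zero $p$-th power, so $d/du$ is injective on it.

It remains to show that $\bar\psi(f_F^i)=0$. Let $\sigma_{i+1}$ be the generator of $\calL$ over $R_0^{i+1}$ and put $\sigma'=p^{-1}d_1\sigma_{i+1}$. This section is fixed by $P'$. If $X\to X'$ is the isogeny of degree $p$ defining $d_1$, then $\sigma'$ pulls back to $\sigma_{i+1}$ under the dual isogeny $X'\to X$. Modulo $\gotq$ the dual isogeny is the Verschiebung, which pulls $\sigma$ back to $u\sigma^{(p)}$, and $\sigma^{(p)}$ differs from $\sigma_{i+1}$ by a unit of $\kk[[u^p]]$. So $\sigma'$ has norm $1$ and its reduction lies in
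$$
\kk[[u^p]]^\times u^{-1}\sigma=\kk[[u^p]]^\times u^{-p/(p-1)}\gota\subset\II^p\gota .
$$
Write the $i$-th component of $F(v_0)$ as $h\sigma'^k$. Then $\psi(h)=0$ by \eqref{eq:depl}, and $f_F^i$ is the reduction of $h$ times an element of $\II^p$.
\end{proof}

\subsection{An upper bound for the rank.}

Write $\calO_{K_p}=\Z_p[\xi]$, with $\xi$ a uniformizer if $p$ is ramified. Put $\gamma=\exp(p^2\xi)$ and let $\Gamma\simeq\Z_p$ be the closed subgroup of $T$ that it generates. It maps isomorphically onto the image of $1+p^2\calO_{K_p}$ in $\Tb$. The index $d=[\Tb:\Gamma]$ is $p(p+1)$ if $p$ is inert and $2p^2$ if $p$ is ramified.

Put $j=0$ in the inert case and $j=1$ in the ramified case. The element $\gamma_m=\gamma^{p^m}$ is congruent to $1+p^{m+2}\xi$ modulo $p^{m+3}$, so (e) applies to it with $l=2(m+2)+j$. Writing $\gamma_mu=u(1+\epsilon_m)$ in $\kk[[u]]$ and $i_m=\ord(\epsilon_m)$, we obtain
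\begin{equation}\label{eq:keating}
\lim_{m\to\infty}\Bigl(1-\frac1p\Bigr)\frac{i_m}{p^m}=p(p+1)+jp(p-1)=d .
\end{equation}

\begin{pro}\label{pr:upper}
The module $\MM^\circ$ is free of rank at most $2d$ over $\calO[[\Gamma]]$.
\end{pro}

\begin{proof}
Let $V=V^i$. For $f\in V$ put $\val(f)=\ord(u\,df/du)$; this is the least exponent in $f$ which is a $p$-adic unit. The map $u\,d/du$ is injective and linear over the complete field $\kk((u^p))$, over which $V$ is finite dimensional. Hence there is a constant $C$ with
$$
\ord(f)\leq\val(f)\leq\ord(f)+C\qquad(f\in V).
$$
The subspaces $V_t=\{f\in V:\val f\geq t\}$ are stable under $\Gamma$, because automorphisms preserve the order of a differential. Counting the units of $\Z_p$ in $a+\Z$ gives
\begin{equation}\label{eq:count}
\dim_\kk V_t/V_{t+l}\leq(1-1/p)\,l+2\qquad(l\geq0).
\end{equation}

For every exponent $b$ we have $\gamma_m(u^b)=u^b(1+\epsilon_m)^b$. So $(\gamma_m-1)f$ differs from $\epsilon_mu\,df/du$ by a series of order at least $\ord(f)+2i_m$. Take $m$ so large that $i_m>C$. Then $\ord((\gamma_m-1)f)=\val(f)+i_m$, and therefore
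\begin{equation}\label{eq:shift}
\val(f)+i_m\leq\val((\gamma_m-1)f)\leq\val(f)+i_m+C .
\end{equation}
Fix $t_0$. For large $t$, the kernel of $\gamma_m-1$ on the finite dimensional space $V_{t_0}/V_t$ lies in $V_{t-i_m-C}/V_t$. The cokernel has the same dimension as the kernel. Letting $t\to\infty$ and using \eqref{eq:count}, we get
$$
\dim_\kk V_{t_0}/(\gamma_m-1)V_{t_0}\leq(1-1/p)(i_m+C)+2 .
$$
By \eqref{eq:shift}, the operator $\gamma_m-1=(\gamma-1)^{p^m}$ is injective and topologically nilpotent on the complete space $V_{t_0}$. So $V_{t_0}$ is free of finite rank over $\kk[[\Gamma]]=\kk[[\gamma-1]]$, and the dimension above is $p^m$ times the rank. By \eqref{eq:keating} the rank is at most $d$.

By proposition \ref{pr:norms}, for $F\in\MM^\circ$ the $i$-th component of $F(v_0)$ lies in the set of $P$-invariant elements of $p^{-c}(R_n^i\otimes\calO)\sigma^k$ of norm at most $1$. This set is a finitely generated $R_0^i$-module stable under $\Gamma$. Reduction is $R_0^i$-linear on it, hence continuous, with image a finitely generated $\kk[[u]]$-module. So $\MM^\circ$ is stable under $\calO[[\Gamma]]$, and the orders of the $f_F^i$ are bounded below by some $t_0$. Moreover $\Gamma$ fixes $\gota$ and $\theta_0\equiv1\bmod\varpi$ on $\Gamma$. Thus $F\mapsto(f_F^0,f_F^1)$ is a $\kk[[\Gamma]]$-linear injection
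$$
\MM^\circ/\varpi\MM^\circ\hookrightarrow V_{t_0}^0\oplus V_{t_0}^1 ,
$$
and $\MM^\circ/\varpi\MM^\circ$ is free of rank at most $2d$. The module $\MM^\circ$ is $\varpi$-adically separated and has no $\varpi$-torsion, and $\calO[[\Gamma]]$ is $\varpi$-adically complete. So a lift of a basis is a basis.
\end{proof}

Each component of $\Lambda$ is a domain finite over $\calO[[\Gamma]][1/p]$, and they all have the same rank over it. It follows that $\MM$ is finitely generated and torsion free, hence free, over each component, and that
\begin{equation}\label{eq:average}
\text{the average of the ranks of $\MM$ over the components of $\Lambda$ is at most $2$.}
\end{equation}

\begin{rem}\label{re:linear}
Let $\theta=\theta_0\nu$, where $\nu$ is a continuous character of $\Tb$ with values in a finite extension of $L$. An $L$-linear map $\ell\colon\MM\to\C_p$ with $\ell(aF)=\theta(a)\ell(F)$ for $a\in T$ will be called a \emph{$\theta$-functional}. It is automatically $\Lambda$-linear for the homomorphism $\nu\colon\Lambda\to\C_p$. Indeed it kills $q(\gamma)\MM$, where $q$ is the minimal polynomial of $\nu(\gamma)$, and $L[\Tb]$ surjects onto $\Lambda/q(\gamma)\Lambda$ by Weierstrass division. So the space of $\theta$-functionals has dimension equal to the rank of $\MM$ over the component containing $\nu$.
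\end{rem}

\subsection{The two CM types.}\label{se:types}

For the lower bound we need two functionals with the same character. They occur just outside the range of interpolation, at $r=-1$.

Choose $j_B\in B^\times$ and $j_G\in G$ which normalize $K_p$ and $\rho(K_p)$ and induce the conjugation on them. Put $\bar x=x\,(j_B,j_G)$. This point is also fixed by all $(a,\rho(a))$, and its period is the line of $\bar\omega$.

Let $\VV=\Sym^{k-2}\DD\otimes\bigwedge^2\DD$. To a section $h=fs^k$ of $\calL^k$, where $s$ is any local generator of $\calL$, attach the $\VV$-valued $1$-form
$$
\KS(h)=f\,s^{k-2}\otimes(s\wedge ds).
$$
This does not depend on $s$ and is equivariant for $B^\times\times G$. Here $(b,g)$ acts on a $\VV$-valued function by $((b,g)H)(y)=(b^*)^{-1}H(y(b,g))$, and likewise on forms.

Let $\MM'$ be the space of $F\in\MM\otimes\C_p$ such that every $\KS(F(v))$ has an analytic primitive on some layer of the tower. It is stable under $B^\times$. For $F$ to belong to $\MM'$ it is enough that $\KS(F(v_0))$ be exact on $M_n^0$ and $M_n^1$. So $\MM'$ has finite codimension, by (f).

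Let $\chi_p$ be a smooth character of $T$ extending $\vep_p^{-1}$, and put $\theta(a)=\chi_p(a)a^{1-k}\bar a^{-1}$. Call $\theta$ \emph{good} if
\begin{itemize}
\item $\chi_p^{-1}$ occurs in $\pi_p$;
\item $\chi_p$ is non-trivial on the group $T^1$ of elements of norm one;
\item $\theta(\gamma)$ is not an eigenvalue of $\gamma\in B^\times$ on $(\MM\otimes\C_p)/\MM'$.
\end{itemize}
Each condition excludes finitely many $\chi_p$. Hence every component of $\Lambda$ contains $\theta/\theta_0$ for some good $\theta$.

Let $\theta$ be good and $F\in\MM'$. The primitives of $\KS(F(v_{\chi_p}))$ differ by locally constant functions, on which $\rho(T^1)$ acts trivially by (c). So exactly one primitive $H_F$ is a $\chi_p^{-1}$-eigenvector for the compact group $\rho(T^1)$. By uniqueness it is a $\chi_p^{-1}$-eigenvector for all of $\rho(T)$, and $H_{bF}=bH_F$ for $b\in B^\times$. Let $\lambda(F)$ and $\bar\lambda(F)$ be the coefficients of $\omega^{k-2}\otimes(\omega\wedge\bar\omega)$ in $H_F(x)$ and $H_F(\bar x)$.

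At both points $y=x,\bar x$ we have $H_{aF}(y)=\chi_p(a)(a^*)^{-1}H_F(y)$ for $a\in T$. So $\lambda$ and $\bar\lambda$ both transform by $\theta$. By the third condition and the snake lemma, $\MM'$ and $\MM\otimes\C_p$ have the same quotient by $\gamma-\theta(\gamma)$. Thus $\lambda$ and $\bar\lambda$ extend uniquely to $\theta$-functionals.

\begin{pro}\label{pr:lower}
Let $S$ be as in lemma \ref{le:jets} and let $\theta$ be good. Then $\lambda$ and $\bar\lambda$ are linearly independent on $S$.
\end{pro}

\begin{proof}
As $S$ is infinite dimensional, $S\cap\MM'\neq0$. So we may assume $S\subset\MM'$. Suppose $A\lambda+\bar A\bar\lambda=0$ on $S$. By remark \ref{re:cont}, for $F\in S$ the same relation holds between the values of $bH_F$ at $x$ and $\bar x$, for all $b$ near $1$ in $\GL_2(\C_p)$. We drop the factor $\omega\wedge\bar\omega$, which unipotent elements fix.

Take $b=n_t$. It preserves the coefficient of $\omega^{k-2}$, fixes $\bar x$, and moves $x$ to the point $w=t$. If $f(w)s^k$ is the germ of $F(v_{\chi_p})$ at $x$, the relation becomes
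$$
A\Bigl(\lambda(F)+\int_0^tf(w)\,dw\Bigr)+\bar A\bar\lambda(F)=0 .
$$
Hence $Af=0$. As in lemma \ref{le:jets} we can choose $F$ with $f\neq0$, so $A=0$.

Now take $b=\bar n_t$. Write the germ of $F(v_{\chi_p})$ at $\bar x$ as $g(w')(\bar\omega+w'\omega)^k$, and choose $F$ with $g\neq0$. Then $dH_F=-g(w')(\bar\omega+w'\omega)^{k-2}dw'$, and $\bar n_t$ moves $\bar x$ to the point $w'=t$. So
$$
(\bar n_tH_F)(\bar x)=(\bar n_t^*)^{-1}H_F(\bar x)-\int_0^tg(w')\bigl(\bar\omega+(w'-t)\omega\bigr)^{k-2}dw' .
$$
The first term is a polynomial in $t$ of degree at most $k-2$. The $(k-1)$-th derivative of the coefficient of $\omega^{k-2}$ is therefore $\pm(k-2)!\,g(t)$. Hence $\bar Ag=0$ and $\bar A=0$.
\end{proof}

\begin{thm}\label{th:rank}
The module $\MM$ is free of rank two over $\Lambda$.
\end{thm}

\begin{proof}
Apply proposition \ref{pr:lower} to $S=\MM\otimes\C_p$. By remark \ref{re:linear}, $\MM$ has rank at least two over every component of $\Lambda$. By \eqref{eq:average} every rank equals two.
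\end{proof}

\subsection{Signs.}

Suppose that $\pi_p\simeq\pi_p\otimes\eta$. Choose an involution $\iota$ of $\pi_p$ with $\iota g=\eta(\det g)\,g\iota$ for $g\in G$. It commutes with $\rho(T)$, so we can define $\sg(\chi_p)=\pm1$ by
$$
\iota v_{\chi_p}=\sg(\chi_p)\,v_{\chi_p}.
$$

\begin{pro}\label{pr:signs}
There is a decomposition $\MM=\MM^+\oplus\MM^-$ into free $\Lambda$-modules of rank one such that, for all $\theta\in\Theta$, the functional $\ell_\theta$ vanishes on $\MM^{-\sg(\chi_p)}$.
\end{pro}

\begin{proof}
By (c) there is a locally constant function $\vartheta$ on some $M_m$, with values $\pm1$, such that $\vartheta(x)=1$ and $(b,g)\vartheta=\eta(\Nrd b\cdot\det g)\vartheta$. Put $F^*(v)=\vartheta\,F(\iota v)$. This is an involution of $\MM$. It is $\Lambda$-linear, because $T$ fixes $\vartheta$ and multiplication by $\vartheta$ is continuous. Let $\MM^\pm$ be its eigenspaces. Clearly $\ell_\theta(F^*)=\sg(\chi_p)\ell_\theta(F)$.

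We have $\Nrd(j_B)\det(j_G)=j_B^2j_G^2$. Here $j_G^2$ is a norm from $K_p$ and $j_B^2$ is not, since $B$ is a division algebra. So $\vartheta(\bar x)=-1$. The involution preserves $\MM'$, and for good $\theta$ we have $H_{F^*}=\sg(\chi_p)\vartheta H_F$. Thus the non-zero functionals $\lambda$ and $\bar\lambda$ factor through opposite eigenspaces. Each eigenspace therefore has rank at least one, hence exactly one, over every component.
\end{proof}

\begin{rem}
If $\pi_p$ is unramified, evaluation at the spherical vector identifies $\MM$ with a space of pairs of bounded power series in $u$, namely the solutions of the equation $T_ph=a_ph$ on the two discs. For $p$ inert, the condition $\pi_p\simeq\pi_p\otimes\eta$ then means $a_p=0$. Normalize $\iota$ to fix the spherical vector of the vertex of the tree fixed by $\rho(T)$. If $\chi_p$ has conductor $p^m$, then $v_{\chi_p}$ is the projection of the spherical vector of a vertex at distance $m$ from it \cite{GP}. Hence $\sg(\chi_p)=(-1)^m$.
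\end{rem}

\section{Interpolation}

\subsection{Toric periods and central values.}\label{se:toric}

Let $\phi$ be a pure tensor and let $\Phi\in\pi$ be the automorphic form whose value at $g\in D^\times(\A_f)$ is $\delta_k^{(r)}(g(\phi\otimes v_{\chi_p}))(\tau)$. It is a $\chi_\infty^{-1}$-eigenvector for $\rho(\C^\times)$, and $J(\phi,\chi)$ is its toric period against $\chi$. Choose $j\in D^\times$ with $j\rho(a)=\rho(\bar a)j$. The form $\Phi'(g)=\Phi(gj)\vep(\Nrd g)^{-1}$ lies in the contragredient of $\pi$. The substitution $t\mapsto\bar t$ shows that its period against $\chi^{-1}$ is again $J(\phi,\chi)$. Waldspurger's theorem \cite{Wal}, in the form of \cite[Theorem 1.4]{YZZ}, now gives \eqref{eq:wald} with
$$
A(\phi,\chi)=C_{\pi,K}\prod_v\alpha_v(\Phi_v,\Phi'_v).
$$
Here $C_{\pi,K}\neq0$ does not depend on $\phi$ or $\chi$, and $\alpha_v$ is the normalized integral of a matrix coefficient against $\chi_v$. Almost all factors equal $1$. The factor at $v$ is non-zero exactly when some $\chi_v^{-1}$-equivariant functional on $\pi_v$ is non-zero on $\Phi_v$. This always holds at $p$ and at $\infty$, where $\Phi_v$ is an eigenvector.

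Now let $\phi\in\pi^p$ be arbitrary, let $U$ be as in the introduction, and take $\theta_0=\hat\chi_{0,p}$. The subgroup $\Tb$ has finite index $h$ in $\calG_U$. Choose representatives $t_1=1,t_2,\dots,t_h$ of the cosets with trivial component at $p$, and put
$$
m_l=h^{-1}\chi_0(t_l)\,F_{\rho(t_l)\phi}\in\MM .
$$

\begin{pro}\label{pr:period}
Let $\chi\in\gotX_U$, $\nu=\hat\chi/\hat\chi_0$ and $\theta=\hat\chi_p$. Then
\begin{equation}\label{eq:period}
\frac{J(\phi,\chi)}{r!\,\Omega^{k+2r}}=\sum_{l=1}^h\nu(t_l)\,\ell_\theta(m_l).
\end{equation}
For every $\theta\in\Theta$ there are exactly $h$ characters $\chi\in\gotX_U$ with $\hat\chi_p=\theta$, and the corresponding $h\times h$ matrix $(\nu(t_l))$ is invertible.
\end{pro}

\begin{proof}
The integrand defining $J(\phi,\chi)$ is invariant under $U$ and under $K_p^\times$. So the integral is the average of its values at the $t_l$, and \eqref{eq:period} follows from \eqref{eq:maass}.

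The character $\theta/\theta_0$ of $\Tb$ has $h$ extensions $\nu$ to $\calG_U$. For each of them $\hat\chi_0\nu$ is locally algebraic, so it is the avatar of an element of $\gotX_U$. The extensions differ by the characters of $\calG_U/\Tb$, and the matrix is invertible by orthogonality.
\end{proof}

\subsection{Proof of theorem \ref{th:main} and of its corollary.}

By lemma \ref{le:global} we have $\MM\neq0$, so theorem \ref{th:rank} applies. Choose a $\Lambda$-basis $F_1,F_2$ of $\MM$ and put
$$
E_i(\theta)=\ell_\theta(F_i)=c_r\bigl(F_i(v_{\chi_p})\bigr)\qquad(i=1,2).
$$
Only the local data enter this definition: a basis remains a basis when $\theta_0$ is changed or $L$ is enlarged. By remark \ref{re:linear}, if $\theta=\theta_0\nu$ then
\begin{equation}\label{eq:basis}
\ell_\theta(a_1F_1+a_2F_2)=E_1(\theta)\nu(a_1)+E_2(\theta)\nu(a_2)\qquad(a_1,a_2\in\Lambda).
\end{equation}
Since $\ell_\theta\neq0$ by lemma \ref{le:jets}, the pair $(E_1(\theta),E_2(\theta))$ is never $(0,0)$.

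\begin{proof}[Proof of theorem \ref{th:main}]
\emph{Part 1.} A pair of measures on $\calG_U$ can be written uniquely as $\mu_i=\sum_l[t_l]a_{l,i}$ with $a_{l,i}\in\Lambda$. Setting $m_l'=a_{l,1}F_1+a_{l,2}F_2$ gives a bijection between such pairs and $\MM^h$. By \eqref{eq:basis}, the right hand side of \eqref{eq:main} equals $\sum_l\nu(t_l)\ell_\theta(m'_l)$. By proposition \ref{pr:period}, formula \eqref{eq:main} holds for all $\chi\in\gotX_U$ if and only if $\ell_\theta(m_l')=\ell_\theta(m_l)$ for all $l$ and all $\theta\in\Theta$. By lemma \ref{le:sep} this means $m'_l=m_l$ for all $l$. This proves existence and uniqueness, and the last assertion follows from \eqref{eq:wald}.

\emph{Part 2.} Suppose that $E$ exists. Decompose the measure attached to $\phi$ along the cosets of $\Tb$, invert the matrix of proposition \ref{pr:period}, and look at $l=1$. We obtain $a_\phi\in\Lambda$ such that
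$$
\ell_\theta(F_\phi)=E(\theta)\,\nu(a_\phi)\qquad\text{for all }\theta=\theta_0\nu\in\Theta .
$$
Lemma \ref{le:sep} then gives $a_{\phi'}F_\phi=a_\phi F_{\phi'}$ for all $\phi,\phi'$.

Fix a component of $\Lambda$ and a good character on it. By lemma \ref{le:global} and proposition \ref{pr:lower}, we can choose $\phi,\phi'$ with $\lambda(F_\phi)\bar\lambda(F_{\phi'})\neq\lambda(F_{\phi'})\bar\lambda(F_\phi)$. Then $F_\phi$ and $F_{\phi'}$ are linearly independent over that component, so $a_\phi$ vanishes on it. The projection of $F_\phi$ to the component is thus killed by all $\ell_\theta$. It is zero by lemma \ref{le:sep}, which contradicts the independence.

\emph{Part 3.} Take for $F_1$ and $F_2$ generators of the modules $\MM^+$ and $\MM^-$ of proposition \ref{pr:signs}.
\end{proof}

\begin{proof}[Proof of corollary \ref{co:main}]
\emph{Part 1.} As $\MM$ is noetherian, the submodule generated by all $F_\phi$ is generated by finitely many of them, say by $F_{\phi_1},\dots,F_{\phi_m}$ with the $\phi_i$ pure tensors. Choose $U$ small enough for all the $\phi_i$. Let $\theta\in\Theta$. By lemmas \ref{le:jets} and \ref{le:global}, $\ell_\theta$ does not vanish on this submodule. By remark \ref{re:linear}, $\ell_\theta(F_{\phi_i})\neq0$ for some $i$. By proposition \ref{pr:period}, $J(\phi_i,\chi)\neq0$ for one of the $h$ characters $\chi\in\gotX_U$ with $\hat\chi_p=\theta$. Now apply \eqref{eq:wald}.

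\emph{Part 2.} Since $L(\pi_K\otimes\chi_1,\frac12)\neq0$, the local root numbers of $\pi_K\otimes\chi_1$ single out a quaternion algebra on which the toric period against $\chi_1$ is not identically zero \cite[Theorems 1.3 and 1.4]{YZZ}. This algebra is split at $p$ and at $\infty$, because $\chi_1\in\gotX$. We replace $D$ by it and $\pi$ by its Jacquet--Langlands transfer. This changes neither $\gotX$ nor the $L$-values.

Choose a pure tensor $\phi$ with $J(\phi,\chi_1)\neq0$, and let $\mu$ be the measure attached to the sign of $\chi_1$ by part 3 of the theorem. The Galois group of the anticyclotomic $\Z_p$-extension is a quotient of $\calG_U$. On its characters $\nu$, the function $\nu\mapsto\int\nu\,\hat\chi_1/\hat\chi_0\,d\mu$ is given by an element of $\calO[[X]][1/p]$, and it is non-zero at $\nu=1$. By Weierstrass preparation it has finitely many zeros. The interpolation factor does not vanish at the characters of this sign. So $J(\phi,\chi)\neq0$ for all but finitely many of the $\chi$ in the statement, and \eqref{eq:wald} finishes the proof.
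\end{proof}

\end{document}
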